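\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\ff}{\mathbf f}\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Mp}{\mathrm{Mp}}\newcommand{\GL}{\mathrm{GL}}
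\newcommand{\Ind}{\operatorname{Ind}}\newcommand{\pr}{\mathrm{pr}}

\begin{document}
\title[Fourier--Jacobi coefficients in degree three]{On the Petersson norms of Fourier--Jacobi coefficients of Siegel cusp forms of degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be a Siegel cusp form of weight $k$ for $\Sp_6(\Z)$, with Fourier--Jacobi coefficients $\phi_m$. We prove that $\langle\phi_m,\phi_m\rangle\ll_{F,\eps}m^{k-1+\eps}$. This is Kohnen's conjecture in degree three, and the exponent is best possible. We write Kloosterman twists of these norms as matrix coefficients of Hecke operators on products of $F$ with theta series, and bound them on average by means of the endoscopic classification for $\Mp_6$. A single norm is then recovered by a circle method on the space of planar lattices with a character. The conjecture in degree two is not reached by our method.
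\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Fourier--Jacobi coefficients $\phi_m$ of a Siegel cusp form of weight $k$ take over much of the role played by the Fourier coefficients of an elliptic cusp form. Their Petersson norms were first studied by Kohnen and Skoruppa in \cite{KSk}, who obtained a Rankin--Selberg integral for $\sum\langle\phi_m,\phi_m\rangle m^{-s}$ in degree two. Yamazaki extended this to every degree in \cite{Ya}. The series has its rightmost pole at $s=k$, so that $\langle\phi_m,\phi_m\rangle$ has size $m^{k-1}$ on average. Kohnen conjectured in \cite[\S4]{K2} (see \cite{KP} for arbitrary degree) that
\begin{equation}\label{conj}
\langle\phi_m,\phi_m\rangle\ll_{F,\eps}m^{k-1+\eps}
\end{equation}
for every $m$. In degree one, this is Deligne's theorem.

In higher degree, the norms are not Hecke eigenvalues, and general bounds have come from other sources. Landau's method gave Kohnen in \cite{K1} the exponent $k-4/9$ in degree two, and B\"ocherer and Kohnen carried that method to higher degree in \cite{BK}. It misses \eqref{conj} by a power of $m$. Very recently, Wang and Yi reached $k-2/3$ in degree two in \cite{WY}, by averaging around torsion points. The conjecture itself was proved for Saito--Kurokawa lifts by Kohnen and Sengupta in \cite{KSe} and for Duke--Imamo\u{g}lu--Ikeda lifts by Kumar and Paul in \cite{KP}. For eigenforms of degree two which are not lifts, Paul, Pitale, Saha and Schmidt obtained in \cite{PPSS} a bound of the same strength for the associated forms of half-integral weight, assuming the refined Gan--Gross--Prasad conjecture and the generalised Riemann hypothesis. We know of no earlier proof of \eqref{conj} for an eigenform which is not a lift.

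Our main result, Theorem \ref{main}, is that \emph{\eqref{conj} holds for every cusp form on $\Sp_6(\Z)$}. The proof has two parts. In the first, we consider the norms with $m$ of size $X$, twisted by a Kloosterman sum $S(m,b;q)$. Once certain terms indexed by the divisors of $q$ are added, such a sum is a matrix coefficient of a Hecke operator $T_q$ on the product of $F$ with a theta series of index $b$. The cosets which appear are those of a Siegel Eisenstein series restricted to three diagonal blocks, a construction studied in degree two by Heim in \cite{He}. In degree one, identities of a similar nature are due to Bir\'o \cite{Bi} and Nelson \cite{Ne}. We determine which representations of $\Mp_6$ can occur, and bound $T_q$ in mean square (Proposition \ref{spectral}). In the second part, we regard the twisted sums as sums along the lines of a planar lattice, that is, as a discrete Radon transform, and invert this transform by a circle method. The typical sizes are $q\approx X^{2/3}$ and $b\approx X^{1/3}$.

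In degree $n$, the same count suggests a loss of $X^{1-n/3}$ against \eqref{conj}. Three is therefore the first degree which the method can reach, and it does so with nothing to spare. We obtain no asymptotic formula, and degree two remains open. We use Arthur's classification \cite{Ar} and its metaplectic counterpart, due to Gan and Ichino \cite{GI} and W.-W.~Li \cite{WL}. The statements needed are Propositions \ref{pi} and \ref{mp}. Their foundations are completed by \cite{AG}, \cite{Is} and the recent preprint \cite{HD} on the weighted fundamental lemma.

\begin{notation}
We write $e(x):=e^{2\pi ix}$, $S(m,b;q)$ for the Kloosterman sum and $c_r(n)$ for the Ramanujan sum. Let $V:=\Q^6$, with symplectic form $[\,,\,]$, and let $G:=\Sp(V)$, $K:=G(\widehat\Z)$. We denote by $P_d$ the stabiliser of a $d$-dimensional isotropic subspace. Induction is normalised, and on metaplectic groups it includes the usual Weil index. Implied constants may depend on $F$ and $\eps$. From Section \ref{kloo} on, $X$ is a large integer and
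\[
N:=X^{1/2},\qquad U:=X^{1/6},\qquad Z:=X^{\eps}.
\]
We write $A\prec B$ if $A\ll Z^CB$ for an absolute constant $C$. A quantity is \emph{negligible} if it is $O(X^{-C})$ for every $C$. All dyadic parameters lie between two fixed powers of $X$.
\end{notation}

\section{Preliminaries}

\begin{defn}
Let $F$ be a cusp form of weight $k$ for $\Sp_6(\Z)$, and write $F\left(\begin{smallmatrix}\tau&z\\ z^t&\tau'\end{smallmatrix}\right)=\sum_{m\ge1}\phi_m(\tau,z)e(m\tau')$, with $\tau=u+iv\in\mathbb H_2$ and $z=x+iy\in\mathbb C^2$. We set
\[
\langle\phi_m,\phi_m\rangle:=\int|\phi_m(\tau,z)|^2(\det v)^{k-4}e^{-4\pi m\,y^tv^{-1}y}\,du\,dv\,dx\,dy,
\]
integrated over a fundamental domain for the Jacobi group.
\end{defn}

By the triangle inequality, we may assume that $F$ is a Hecke eigenform. Then $k$ is even and $k\ge12$ (see \cite{Ts}).

We identify $G(\Q)\backslash G(\A)/K$, with its probability measure, with the space $\cX$ of self-dual lattices $L\subset V_\R$, and put $f(g^{-1}\Z^6):=(F|_kg)(i1_3)$. This function and its derivatives are bounded by a constant times any given power of the minimum of $L$. For $a\in V_\R$, let $n_a(x)y:=y+x[a,y]a$. The sign of $[\,,\,]$ is chosen so that $n_a(-x)$ is the translation $\tau'\mapsto\tau'+x$ when $a$ is the third basis vector. We will use Siegel's formula
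\begin{equation}\label{siegel}
\int_\cX\sum_{0\ne a\in L}h(a)\,dL=\int_{V_\R}h(a)\,da.
\end{equation}
Let $\cN_r(L)$ be the number of $a\in L$ with $|a|\le r$. For bounded $r$, we have $\cN_r\ll(\det\operatorname{Im})^{1/2}$ on Siegel's fundamental domain, and hence $\cN_r\in L^3(\cX)$.

For $\gamma\in G(\A_f)$, let $D(\gamma)$ be the index of $\widehat\Z^6\cap\gamma\widehat\Z^6$ in $\widehat\Z^6$, and let $\Xi$ be Harish-Chandra's function. A spherical function whose exponents are at most $\theta$ in absolute value is bounded by $D^\theta\Xi$, and Macdonald's formula gives
\begin{equation}\label{xi}
\sum_{\gamma\in G(\A_f)/K,\ D(\gamma)=D}\Xi(\gamma)\ll D^{3+\eps}.
\end{equation}

Let $\pi$ be the cuspidal representation generated by $f$. In Arthur parameters, $\tau[d]$ denotes the product of $\tau$ with the $d$-dimensional representation of $\mathrm{SL}_2$.

\begin{proposition}\label{pi}
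The standard parameter of $\pi$ is either generic without one-dimensional constituents, or $\mathrm{Sym}^2g_1\boxplus g_2[2]$ for elliptic eigenforms $g_1,g_2$ of level one (Miyawaki type). Its cuspidal constituents are tempered, so the exponents of each $\pi_p$ are at most $1/2$. For every prime $\ell$, there is an $\ell$-adic Galois representation $r_F$, unramified outside $\ell$, whose Frobenius eigenvalues are the seven Satake parameters of $\pi_p$.
\end{proposition}
\begin{proof}
See \cite[\S9]{CR} or \cite[\S9]{KY} for the parameters, and \cite[\S8.2]{CL} for the rest.
\end{proof}

\begin{proposition}\label{mp}
Fix an additive character. Every irreducible genuine $\sigma$ in the discrete spectrum of $\Mp_{2n}$ has a parameter $\Psi=\boxplus\,\tau_i[d_i]$ of dimension $2n$, where $\tau_i$ is cuspidal, symplectic for odd $d_i$ and orthogonal for even $d_i$. It gives the infinitesimal character of $\sigma_\infty$ and the Satake parameters of every unramified $\sigma_p$. Moreover:
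\begin{itemize}
\item If $\Psi$ is generic (all $d_i=1$), then each $\sigma_p$ has $L$-parameter $\Psi_p$, and hence exponents less than $1/2$.
\item If $n=3$, $\Psi=\tau[3]$ and $\tau_p=\nu\boxplus\nu^{-1}$ with $\nu$ unitary, then $\sigma_p$ is a summand of $\Ind_{P_3}(\nu\circ\det)$.
\end{itemize}
\end{proposition}
\begin{proof}
See \cite[Theorems 1.1, 1.4]{GI} and \cite{WL}. The last statement is the reduction to good parity in \cite{WL}.
\end{proof}

\section{Hecke Operators and $L$-functions}

\subsection{Theta series and Hecke operators}
Let $b\neq0$ be an integer and $\psi_b$ the character of $\A/\Q$ equal to $e(bx)$ on $\R$. Let $\rho$ be the Schr\"odinger representation, normalised by $\rho(a)\rho(a')=\psi_b([a,a'])\rho(a+a')$, and let $\omega$ be the Weil representation. For the theta series, Poisson summation gives
\begin{equation}\label{poisson}
\theta(\varphi)(g)\overline{\theta(\varphi')(g)}=\sum_{a\in V}\langle\rho(g^{-1}a)\varphi,\varphi'\rangle .
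\end{equation}
At each place $v$, the trace of $\rho(a)$ is $|2b|_v^{-3}$ times the Dirac measure at $0$.

For $t^2\mid b$, let $\pr_t$ be the projection onto the vectors of $\omega_f$ fixed by $\rho(t^{-1}\widehat\Z^6)$. Let $(\varphi^{(j)})$ be an orthonormal basis of the range of $\pr_1$. For a function $f_1$ on $\cX$ and a Schwartz function $\varphi$ on $\R^3$, we put
\[
\Theta_b(f_1\otimes\varphi):=\sum_jf_1\,\theta(\varphi\otimes\varphi^{(j)})\otimes\overline{\varphi^{(j)}}\ \in\ L^2(G(\Q)\backslash\Mp_6(\A))\otimes\overline\omega_f .
\]
The group $G(\A_f)$ acts diagonally on this space, and $K$ fixes $\Theta_b(f_1\otimes\varphi)$. On the vectors fixed by $K$ and $\pr_1$, we define the self-adjoint operators
\[
T(D,t):=Dt^6\sum_{\substack{\gamma\in G(\A_f)/K\\ D(\gamma)=D}}\pr_t\,\gamma\,\pr_t,\qquad
T_q:=\sum_{\substack{Dt^2r=q\\ t^2\mid b}}t^2c_r(b/t^2)\sum_{t'\mid t}\mu(t/t')T(D,t').
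\]
They are multiplicative in $q$. Their cosets are described as follows.

\begin{defn}\label{height}
Let $L\in\cX$, let $L'\subset\Q L$ be self-dual, $a\in\Q L$ and $x\in\Q$. The \emph{height} of $(L',a,x)$ is the index in $\Z\oplus L'$ of
\[
\{(n,y)\in\Z\oplus L'\mid y+na\in L,\ nx+[a,y]\in\Z\}.
\]
If it equals $q$, then $qa\in L$ and $qx\in\Z$. Let $\cD_L(q,d)$ be the set of $(L',a)$ such that $(L',a,d/q)$ has height $q$. For a Schwartz function $\ff$ on $V_\R$ with values in the smooth vectors of $\pi^K$, and any $b\in\Z$, we set
\[
\cJ_{b,q}(\ff):=\int_\cX\sum_{d\bmod q}e(bd/q)\sum_{(L',a)\in\cD_L(q,d)}\ff(a)(L')\overline{f(L)}\,dL .
\]
\end{defn}

\begin{lemma}\label{trace}
Let $(\varphi_i)$ be a Hermite basis of $L^2(\R^3)$ and $\rho(\ff):=\int\ff(a)\otimes\rho(-a)\,da$. Then
\begin{gather}
\langle T_q\Theta_b(f_1\otimes\varphi'),\Theta_b(f\otimes\varphi)\rangle=|2b|^3\cJ_{b,q}\big(\langle\rho(\cdot)\varphi',\varphi\rangle f_1\big),\label{t1}\\
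\cJ_{b,q}(\ff)=\sum_i\langle\Theta_b(\rho(\ff)\varphi_i),T_q\Theta_b(f\otimes\varphi_i)\rangle.\label{t2}
\end{gather}
If the support of $\ff$ has diameter at most $r$, then also
\begin{equation}\label{norms}
\|\Theta_b(f_1\otimes\varphi)\|^2\ll|b|^3\|f_1\|_\infty^2\|\varphi\|^2,\qquad
\sum_i\|\Theta_b(\rho(\ff)\varphi_i)\|^2\le\iint\cN_r(L)|\ff(a)(L)|^2\,dL\,da .
\end{equation}
\end{lemma}
\begin{proof}
Let $D:=[L:L\cap L']$. By \eqref{poisson}, the contribution of $(L',a)$ to the matrix coefficient of $T(D,t)$ is $Dt^6$ times the trace of $\rho(a)$ composed with the projections attached to $L'/t$ and $L/t$. This vanishes unless $ta=y_0-y_0'$ with $y_0\in L$, $y_0'\in L'$. In that case it equals $|2b|^3e(bx_0)$, where $x_0:=-[y_0,y_0']/t^2$.

Now let $t$ be the exact order of $a$ modulo $L+L'$. The pairs with $y+na\in L$ are generated by $L\cap L'$ and $(t,y_0')$, and form a subgroup of index $tD$. On it, the character $nx+[a,y]$ has order $tr$, where $r$ is the denominator of $t^2(x-x_0)$. So the height is $Dt^2r$. The sum of $e(bx)$ over the $x\bmod1$ with given $r$ is $t^2c_r(b/t^2)e(bx_0)$ if $t^2\mid b$, and zero otherwise. M\"obius inversion in $t$ gives \eqref{t1}, and \eqref{t2} follows from the trace of $\rho$ at the real place.

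For \eqref{norms}, we use \eqref{poisson} with $L'=L$. The first bound follows from \eqref{siegel}, since $\int\rho(a)\,da$ is $|b|^{-3}$ times a reflection. The second sum is at most $\iint\sum_{a'\in L}|\ff(a)(L)\,\ff(a-a')(L)|\,dL\,da$, and we apply Cauchy's inequality.
\end{proof}

\subsection{The mean square of the Hecke operators}
The next lemma is an elementary instance of the branching laws predicted in \cite{GGP}.

\begin{lemma}\label{local}
Let $d\in\{2,3\}$, let $\nu$ be a unitary unramified character and $\alpha:=\nu(p)$. Suppose that there is a non-zero intertwining map $\pi_p\otimes\omega_p\to\Ind_{P_d}(\nu\circ\det\otimes\sigma')$. Then the Satake parameters of $\pi_p$ contain $\alpha$ if $d=2$, and $\alpha p^{\pm1/2}$ if $d=3$.
\end{lemma}
\begin{proof}
We realise $\omega_p$ on Schwartz functions on $\Q_p^d$ with values in the Weil representation of $\Mp_{6-2d}$, and apply Frobenius reciprocity. If the resulting map factored through evaluation at $0$, then $\GL_d$ would act by $(\nu|\cdot|^{-1/2})\circ\det$ on a quotient of the normalised Jacquet module of $\pi_p$. This gives an exponent $d/2\ge1$, which is excluded. So the map is non-zero on functions supported away from $0$, where it has the form $\int\cW_y(f_1\otimes\varphi(y))\,dy$. The functional $\cW_y$ is invariant under the unipotent radical of the parabolic $P_{d-1}$ attached to the kernel of $y$. Under $\GL_{d-1}$, it transforms by $(\nu\circ\det)\delta_{P_d}^{1/2}|\det|^{1/2}=(\nu\circ\det)\delta_{P_{d-1}}^{1/2}$. The claim follows by comparing cuspidal supports.
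\end{proof}

Let $E$ be the projection onto the discrete spectrum with parameters of the form $\tau[3]$, and let $\Omega$ be the Casimir operator.

\begin{proposition}\label{spectral}
Let $\Phi:=\Theta_b(f\otimes\varphi)$ and $Q\ge1$. Then
\begin{align*}
\sum_{q\le Q}\|T_q(1-E)\Phi\|^2&\ll Q^8(Q|b|)^\eps\|\Phi\|^{2-\eps}(\|\Phi\|+\|\Omega\Phi\|)^\eps,\\
\sum_{q\le Q}\|T_qE\Phi\|^2&\ll Q^{10}(Q|b|)^\eps\|E\Phi\|^2 .
\end{align*}
\end{proposition}
\begin{proof}
We expand $\Phi$ spectrally, as in \cite{MW}. Since it decreases rapidly, every $\sigma$ which contributes, discrete or Eisenstein, receives a non-zero map from $\pi\otimes\omega$. It is also unramified outside $2b$.

\emph{The possible parameters.} When $\omega_\infty$ is holomorphic, $\pi_\infty\otimes\omega_\infty$ is a sum of lowest weight modules with lowest types $\det^{k+1/2}\otimes\mathrm{Sym}^j$. It is therefore killed by the central elements of the enveloping algebra which vanish at all the infinitesimal characters
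\begin{equation}\label{inf}
(\lambda,\ k-\tfrac32,\ k-\tfrac52),\qquad\lambda\in\mathbb C .
\end{equation}
The two Weil representations have the same annihilator, so $\sigma_\infty$ has an infinitesimal character \eqref{inf} for either sign of $b$. Up to measure zero, the Eisenstein series which contribute are thus induced from $\GL_1\times\Mp_4$, with infinitesimal character $(k-\frac32,k-\frac52)$ on $\Mp_4$. We call them generic if the parameter on $\Mp_4$ is. As $k\ge12$, a parameter which is not generic has one of three shapes:
\begin{enumerate}
\item[(a)] it contains $\tau[2]$, with $\dim\tau\in\{2,3\}$;
\item[(b)] it is $\tau[3]$;
\item[(c)] it is $\chi[2]\boxplus\Psi'$, with $\chi^2=1$ and $\Psi'$ generic.
\end{enumerate}
In (b) and (c), $\sigma$ is discrete and $\lambda$ lies in a finite set, so finitely many such $\sigma$ occur for given $b$.

\emph{Generic parameters.} For $(q,2b)=1$, the operator $T_q$ acts by a scalar $T_q(\sigma)$. The unramified doubling integral (see \cite{Ga}) gives, with Euler products over $p\nmid2b$,
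\begin{equation}\label{doubling}
\sum_{(q,2b)=1}T_q(\sigma)q^{-z-4}=\frac{L(z+\frac12,\Psi)}{\zeta(z+4)\zeta(2z+2)\zeta(2z+4)\zeta(2z+6)} .
\end{equation}
By \cite[Theorem 2]{XL}, a unitary cuspidal $\tau$ of analytic conductor $C$ satisfies $L(1+\eps,\tau\times\tilde\tau)\ll C^\eps$. Hence the sum of $|T_q(\sigma)|^2$ over these $q\le Q$ is $\ll Q^8(QC(\Psi))^\eps$.

We claim that $C(\Psi)\ll(2|b|(1+|\lambda|))^{O(1)}$. For $p\mid 2b$, $\sigma_p$ has a vector fixed by the principal congruence subgroup of some level $p^r$, with $r\ll\operatorname{ord}_p(2b)$. The $\gamma$-factor of $\Psi_p$ is that of the doubling method (\cite{Ga}, \cite{GS}). In the local functional equation, take the section supported on this subgroup in the open orbit. It has level $p^{O(r)}$, and its zeta integral is the volume of the subgroup. Fix $z$ irrational and sufficiently negative. The normalised intertwining operator is a product of boundedly many abelian $\gamma$-factors and operators of rank one, each of the latter being a sum of $p^{O(r)}$ terms and a geometric series. It therefore increases the supremum on the maximal compact subgroup by at most $p^{O(r)}$. The dual zeta integral converges absolutely, so $\gamma(z,\Psi_p)\ll p^{O(r)}$. Thus the conductor exponent is $O(r)$, as claimed.

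At $p\mid2b$, the matrix coefficients of $\sigma_p$ are $\ll D^{1/2}\Xi$ and those of $\omega_p$ are $\ll D^{-1/2}$. So $\sigma_p\otimes\overline\omega_p$ is tempered, and by \cite[Theorem 2]{CHH} the coefficients of its spherical unit vectors are at most $\Xi$. By \eqref{xi}, we get $\|T(D,t)\|\ll t^6D^{4+\eps}$, and so $\|T_q\|\ll q^{4+\eps}$ for $q\mid(2b)^\infty$. There are $\ll(Q|b|)^\eps$ such $q\le Q$. With H\"older's inequality, this proves the first bound for the generic part of $\Phi$.

\emph{Shape (a) does not occur.} Let $\chi_\tau$ be the central character of $\tau$. If $\dim\tau=2$, then $\chi_\tau\ne1$, and $\tau$ comes from a holomorphic newform $g$ by \eqref{inf}. If $\dim\tau=3$, then $\tau\otimes\chi_\tau$ is the adjoint lift of a non-dihedral newform $g$ (see \cite{Ra}), of weight $k-1$ by \eqref{inf}. Take $\ell$ prime to the level of $g$, and let $r_\tau$ be the irreducible $\ell$-adic representation attached to $\tau$.

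For almost all $p$ with $\chi_\tau(p)=1$, Deligne's theorem shows that $\sigma_p$ is a summand of a representation unitarily induced as in Lemma \ref{local}. So every Satake parameter of $\tau_p$ is one of $\pi_p$. By Chebotarev's theorem, every eigenvalue of $r_\tau$ is one of $r_F$ on all of $\ker\chi_\tau$. The normal subgroup $\ker r_F\cap\ker\chi_\tau$ then acts unipotently in $r_\tau$, hence trivially, and $\ker r_F$ acts by scalars $\pm1$. This kernel contains the inertia groups at all $p\neq\ell$. In dimension two, $\chi_\tau$ is then everywhere unramified. In dimension three, inertia acts by scalars in the representation attached to $g$, so the character of $g$ is a square, although $k-1$ is odd. Both are impossible.

\emph{Shape (b).} Lemma \ref{local} and strong multiplicity one show that $F$ is of Miyawaki type and $\tau=g_2$. For $(q,2b)=1$, \eqref{doubling} gives $T_q(\sigma)\ll q^{9/2+\eps}$. For every $p$, $\sigma_p\otimes\overline\omega_p$ lies in a representation unitarily induced from $P_3$. The coefficients of its spherical unit vectors are thus bounded by the spherical function with exponents $(1,0,-1)$, and $\|T_q\|\ll q^{5+\eps}$ for $q\mid(2b)^\infty$. This proves the second bound.

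\emph{Shape (c) does not occur.} Regard $\chi$ as a Dirichlet character vanishing exactly on the integers not prime to $2b$, and consider
\[
R(z):=\sum_q\chi(q)\langle T_q\Phi,\Phi\rangle q^{-z-4}.
\]
Its generic part converges for $\operatorname{Re}z>1/2$. By \eqref{doubling}, twisted by $\chi$, each $\sigma$ with parameter $\chi[2]\boxplus\Psi'$ which meets $\Phi$ contributes a simple pole at $z=1$ with positive residue. The other terms are regular there. It suffices to show that $R$ is regular at $z=1$.

Give $\Q^2\oplus\Q L$ the symplectic form for which $y\mapsto(0,[a,y],y)$ identifies $\Q L$ with $\mathbf a^\perp/\Q\mathbf a$, where $\mathbf a:=(1,x,a)$. Let $q_0$ be the denominator of $\mathbf a$, and $L_{\mathbf a}\subset\Q L$ the self-dual lattice induced by $\Z^2\oplus L$. The height of $(L',a,x)$ is $q_0[L_{\mathbf a}:L_{\mathbf a}\cap L']$. In \eqref{t1}, the sum over $L'$ therefore gives a Dirichlet series in the Hecke eigenvalues of $f$, which converges for $\operatorname{Re}z>1/2$ by \eqref{xi}. The remaining factor is the integral against $\overline f$ of
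\[
\sum_{x,a}\chi(q_0)q_0^{-z-4}h(x)e(bx)\langle\rho(a)\varphi,\varphi\rangle f(L_{\mathbf a}),
\]
where $h\in C_c^\infty(\R)$ and $\sum_nh(x+n)=1$. This is a Klingen Eisenstein series on $\Sp_8$, attached to a smooth holomorphic section of $\Ind(\chi|\cdot|^z\otimes\pi)$. Its poles with $\operatorname{Re}z>1/2$ are among those of the intertwining operator (\cite{MW}, \cite{La}). By Proposition \ref{pi}, the local operators converge in that region, and the ratio of partial $L$-functions $L(z,\pi\otimes\chi)/L(z+1,\pi\otimes\chi)$ is holomorphic there. So there is no pole.
\end{proof}

\subsection{Forms of Miyawaki type}
The larger eigenvalues on the range of $E$ are offset by the small size of the projection. At the real place, we identify the representations for $b$ and $b/|b|$ by $\rho_b(a)=\rho_{b/|b|}(|b|^{1/2}a)$.

\begin{proposition}\label{miyawaki}
For every smooth vector $\eta$ of $\pi_\infty\widehat\otimes\,\omega_\infty$, we have $\|E\Theta_b(\eta)\|\ll|b|^\eps\|\Theta_{b/|b|}(\eta)\|$.
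\end{proposition}
\begin{proof}
We may assume that $F$ is of Miyawaki type. Let $\Pi_p$ be the local representation of $\mathrm{PGSp}_6$ attached to $F$, with spherical vector $f_0$. Put $d_v:=\operatorname{diag}(p^v1_3,1_3)$ and $f_v:=\Pi_p(d_v)f_0$.

Conjugation by $\operatorname{diag}(|b|1_3,1_3)$ preserves $G(\Q)$, commutes with $E$ and changes $\psi_b$ into $\psi_{b/|b|}$. Up to a real translation, it turns $\Theta_b(\eta)$ into the vector obtained from $\Theta_{b/|b|}(\eta)$ by replacing, for $p^v\,\|\,b$, the vector $f_0$ by $f_v$ and the lattice $\Z_p^6$ by $d_v\Z_p^6$. The vectors of $\omega_p$ fixed by this lattice are the functions on $(2p^v)^{-1}\Z_p^3/\Z_p^3$. Let $B_v$ be an orthonormal basis of them, and write $g_{2,p}=\nu\boxplus\nu^{-1}$. By Proposition \ref{mp}, and working one prime at a time, it suffices to show for every intertwining map $\iota:\Pi_p\otimes\omega_p\to\Ind_{P_3}(\nu\circ\det)$ that
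\[
M_v:=\sum_{\varphi\in B_v}\|\iota(f_v\otimes\varphi)\|^2\le C(v+1)^3M_0,
\]
with $C$ absolute.

Let $\cW_y$ be as in Lemma \ref{local}. The exponents of $\Pi_p$ along $P_3$ give $\cW_y(f')\ll_{f'}|y|^{-5/2-\eps}$ near $0$ for every $f'\in\Pi_p$. So $\int\cW_y(f')\varphi(y)\,dy$ converges for all $\varphi$. It equals $\iota(f'\otimes\varphi)(1)$, because the difference factors through evaluation at $0$.

For primitive $y$, the function $g\mapsto\cW_y(\Pi_p(g)f_0)$ on the Levi subgroup $\GL_2\times\mathrm{GSp}_2$ is $\delta_{P_2}^{1/2}(\nu\circ\det)$ times a spherical Whittaker function. The Satake transform of $T(p)$ is $x_0(1+x_1)(1+x_2)(1+x_3)$, and here $x_1,x_2=\nu(p)p^{\pm1/2}\neq-1$. So this Whittaker function is a Hecke eigenfunction. Its parameters $\beta_1,\beta_2$ have modulus one, since their ratio is a Satake parameter of $\mathrm{Sym}^2g_1$ and the central character is unitary. Put $\lambda_i:=\sum_{j=0}^i\beta_1^j\beta_2^{i-j}$, and $\lambda_i:=0$ for $i<0$. Equivariance under $\GL_3$ now gives
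\[
\cW_{p^jy}(f_v)=c\,p^{3j/2-3v}\zeta_1^v\zeta_2^j\lambda_{v+2j},\qquad|\zeta_1|=|\zeta_2|=1,
\]
with a constant $c$.

The function $\sum_{\varphi\in B_v}|\iota(f_v\otimes\varphi)|^2$ is right invariant under $d_vG(\Z_p)d_v^{-1}$. Computing norms on the opposite unipotent radical, we see that $M_v$ is $p^{6v}$ times its value at $1$. Hence $M_v\ll(v+1)^3|c|^2$. On the other hand, with $x:=\zeta_2p^{-3/2}$,
\[
M_0=\Big|c(1-p^{-3})\sum_{j\ge0}\lambda_{2j}x^j\Big|^2=\Big|\frac{c(1-p^{-3})(1+\beta_1\beta_2x)}{(1-\beta_1^2x)(1-\beta_2^2x)}\Big|^2\gg|c|^2.\qedhere
\]
\end{proof}

\section{Integral Representation and Kloosterman Sums}\label{kloo}

\begin{lemma}\label{bij}
Let $c,l\ge1$ and $d\bar d=1+cc'$. Then $(L',a)\mapsto(n_a(\bar d/c)L',a/c)$ is a bijection from $\cD_L(l,0)$ onto $\cD_L(lc,ld)$.
\end{lemma}
\begin{proof}
Put $n':=cn-\bar d[a,y]$ and $y':=n_a(\bar d/c)y$. Then $y'+n'a/c=y+na$ and $n'd/c+[a/c,y']=dn-c'[a,y]$. As $d\bar d-cc'=1$, this substitution matches the two groups of Definition \ref{height}. Its determinant is $c$.
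\end{proof}

Fix a non-zero $h\in C_c^\infty(1,2)$ with $h\ge0$. By the case $c=1$ of the lemma, the left side of
\[
\int_\cX\sum_{(L',a)\in\cD_L(l,0)}h(l|a|/N)f(n_a(x)L')\overline{f(L)}\,dL=:X^2\sum_mA(m,l)e(mx)
\]
has period one, and this defines $A(m,l)$. For $l=1$, we have $L'=L$ and $a\in L$. The vectors of each given content contribute non-negatively to $A(m,1)$. Unfolding the primitive ones, as in \cite{KSk} and \cite{Ya}, we obtain
\begin{equation}\label{lower}
A(X,1)\gg X^{-2}\langle\phi_X,\phi_X\rangle\int_0^\infty h\big((Xt)^{-1/2}\big)e^{-4\pi Xt}t^{k-4}dt\gg X^{1-k}\langle\phi_X,\phi_X\rangle .
\end{equation}

For smooth $W(t)=\int\widehat W(x)e(xt)\,dx$ supported in $[1/2,2]$, we define
\[
\cK(b,q;W):=\sum_{l\mid q}\sum_mA(m,l)S(m,b;q/l)W(ml^2/X).
\]
Sorting the classes $d\bmod q$ by $l=(d,q)$, Lemma \ref{bij} gives the integral representation
\begin{equation}\label{intrep}
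X^2\cK(b,q;W)=\cJ_{b,q}(\ff),\qquad\ff(a)(L):=h(q|a|/N)\int\widehat W(x)f(n_{qa/N}(x)L)\,dx .
\end{equation}
Let $\cK^*(b,q;s)$ be the supremum of $|\cK(b,q;W)|$ over the $W$ with $\|W^{(j)}\|_\infty\le s^j$ for $j\le20$.

\begin{proposition}\label{hecke}
Let $s\ge1$, $0<|b|\ll s^2Q^2/X$ and $N/Q\prec s^{1/2}$. Then
\[
\sum_{q\asymp Q}\cK^*(b,q;s)^2\prec X^{-4}Q^8s^{12}\Big(1+s^{1/6}\frac NQ+s^{4/3}\frac{Q^2}{|b|^6}\Big).
\]
\end{proposition}
\begin{proof}
We measure $a$ in units of $N/Q$, so that $|a|\asymp1$, and put $y:=|b|X/Q^2\ll s^2$. Let $s^{-1}\prec\delta\le1$. By a smooth partition of unity independent of $q$, we cut $\ff$ into $O(\delta^{-6})$ pieces supported in balls of radius $\delta$. Fix one piece, again called $\ff$. Take an orthonormal symplectic basis $a_1,\dots,a_6$ such that the centre of the ball lies on $\R a_1$ and $[a_1,a_i]=0$ for $i\le5$.

The logarithmic derivative of $n_a(x)$ in the direction $a_i$ is a polynomial in $a$ and $x$ of size $O(|x|+x^2|[a,a_i]|)$. So the derivatives of $\ff$ are combinations of vectors $\int\widehat W(x)x^j\pi(n_{qa/Q}(-x))f_1\,dx$, with $f_1$ a derivative of $f$. Such a vector has $L^2$-norm $\ll s^j$ by the spectral theorem, and supremum $\ll s^{j+1/2}$ by Plancherel's formula. Thus
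\begin{equation}\label{seed}
\|\ff(a)\|_2\prec1,\qquad\|\ff(a)\|_\infty\prec s^{1/2},
\end{equation}
and each derivative costs a factor $\prec s^2\delta$ in the directions $a_1,\dots,a_5$, and $\prec s^2$ in the direction $a_6$. Composing $\rho(\ff)$ with $d\rho(a_i)$ replaces $\ff$ by a combination of $\partial_i\ff$ and $y[a,a_i]\ff$. Therefore, with
\[
\mathcal H:=1-(s^2\delta)^{-2}\sum_{i\le5}d\rho(a_i)^2-s^{-4}d\rho(a_6)^2,
\]
we have $\rho(\ff)\mathcal H^3=\rho(\ff')$, where $\ff'$ has the same support and satisfies \eqref{seed}.

The operator $\mathcal H-1$ is a sum of three harmonic oscillators, with spacings comparable to $y/s^4\delta^2$, $y/s^4\delta^2$ and $y/s^4\delta$. So the eigenvalues $h_i$ of $\mathcal H$ satisfy $\sum h_i^{-4}\prec s^{12}\delta^5y^{-3}$. We use its eigenfunctions $\varphi_i$ in \eqref{t2}. For $E'\in\{1-E,E\}$, the square of the corresponding part of $\cJ_{b,q}(\ff)$ is at most
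\[
\Big(\sum_i\|E'\Theta_b(\rho(\ff')\varphi_i)\|^2\Big)\Big(\sum_ih_i^{-6}\|T_qE'\Theta_b(f\otimes\varphi_i)\|^2\Big).
\]
The second factor does not involve $W$. We sum it over $q$ by Proposition \ref{spectral} and \eqref{norms}, noting that $\|\Omega\Theta_b(f\otimes\varphi_i)\|\ll X^{O(1)}h_i^2$. Let $r:=\delta N/Q$ be the true radius of the ball.

For $1-E$, take $\delta:=\min(1,s^{-1/6}Q/N)$. By \eqref{norms} and \eqref{siegel}, the first factor is $\prec r^6(1+sr^6)\ll r^6$. The sum over $q$ is then $\prec r^6Q^8|b|^3s^{12}\delta^5y^{-3}=Q^8s^{12}\delta^{11}$. Adding the pieces multiplies this by $\delta^{-12}$, which gives the first two terms.

For $E$, take $\delta:=1/s$, so that $|b|^{1/2}r\ll1$. By Proposition \ref{miyawaki}, we may use \eqref{norms} with $b/|b|$ in place of $b$. This gains $|b|^{-3}$ in each factor, and involves $\cN:=\cN_{O(1)}$. H\"older's inequality gives $\int\cN|\ff'(a)|^2\le\|\cN\|_3\|\ff'(a)\|_2^{4/3}\|\ff'(a)\|_\infty^{2/3}\prec s^{1/3}$. The total is $\prec Q^{10}s^{12}\delta^{-1}s^{1/3}|b|^{-6}$, which is the third term.
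\end{proof}

When $b/q$ has a small denominator, the sum can be treated directly. Fix a smooth $W_0$ supported in $[1/2,2]$ with $W_0(1)=1$.

\begin{proposition}\label{major}
Let $b\in\Z$, $r:=q/(b,q)$, $W(t)=W_0(t)e(xt)$ and $\lambda:=1+|x|$. If $qr\lambda^2\le NZ^{-2}$, then $\cK(b,q;W)\prec Xq^{-3/2}\lambda^{-k}$.
\end{proposition}
\begin{proof}
The height is unchanged by $(a,x)\mapsto(a+y,x+[y,a])$ for $y\in L$. As $qa\in L$, the coefficient of $\ff(a)(L')$ in $\cJ_{b,q}(\ff)$ is periodic in $a$ modulo $rL$. Lattices with minimum below $1/Z$ contribute negligibly, and each derivative of $\ff$ costs $O(\lambda^2q/N)$. By Poisson summation, we may thus replace the coefficient by its mean density and the sum over $a$ by an integral.

This density depends only on the double coset of $L'$. By the formula for the height in Lemma \ref{trace}, it is $\prec D(q/D)^4$, where $D=[L:L\cap L']$ divides $q$. By \eqref{xi} and Proposition \ref{pi}, the Hecke eigenvalues of $f$ for given $D$ have total size $\prec D^{7/2}$. So $\cJ_{b,q}(\ff)\prec q^{9/2}|\int\langle\ff(a),f\rangle\,da|$, up to a negligible error. Finally $|\langle\pi(n_a(x))f,f\rangle|=(1+x^2|a|^4/4)^{-k/2}\|f\|^2$, so the integral is $\ll(N/q)^6\lambda^{-k}$.
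\end{proof}

\section{Sums over Planar Lattices}

\subsection{Expansion along lines}
Let $\cY$ be the space of pairs $(\Lambda,\xi)$, with $\Lambda\subset\R^2$ a unimodular lattice and $\xi\in\operatorname{Hom}(\Lambda,\R/\Z)$. We give it the invariant probability measure. To a point of $\cY$, we attach the lattice
\[
\cL:=\{(u,N\beta)\mid u\in\Lambda,\ \beta\equiv\xi(u)\bmod1\}\subset\R^3,
\]
of covolume $U^3$. We write $1/(UH)$ for the minimum of its dual. Then $H\gg1$, and the third minimum of $\cL$ is $\ll UH$. A \emph{plane} of $\cL$ is a primitive sublattice of rank two on which the projection to $\Lambda$ is injective.

\begin{defn}
Let $s\ge1$ and $|\vartheta|\le2$. A \emph{weight of type} $(s,\vartheta)$ is a function $w(v)=w^\flat(v_1/N,s(v_2/v_1-\vartheta))$ on $\R^2$, with $w^\flat$ supported in $[1,2]\times[-1,1]$ and having bounded derivatives. The \emph{coordinates of type} $(s,\vartheta)$ of $(u,N\beta)$ are
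\[
y=(y_1,y_2,y_3):=(u_1,\ s(u_2-\vartheta u_1),\ N\beta/s),
\]
and we put $\|u\|:=|y_1|+|y_2|$. A plane has \emph{shape} $(\mu_1,\mu_2)$ if its successive minima in these coordinates are $\asymp U\mu_1,U\mu_2$. It is \emph{good} if its normal $\nu$ in these coordinates satisfies $|\nu_1|+2|\nu_3|\ge2|\nu_2|$.
\end{defn}

Write $v\in\Lambda$ with $v_1>0$ as $lv^0$, with $v^0$ primitive and $l\ge1$. Choose $v'\in\Lambda$ with $\det(v^0,v')=1$, and put $x(v):=-v_1'/v_1^0\in\R/\Z$. Our two functions on $\cY$ are
\begin{align*}
\cA_w&:=\sum_{v\in\Lambda}w(v)e(\xi(v))\sum_mA(m,l)W_0(ml^2/X)e(mx(v)),\\
\cB_w&:=\sum_{v\text{ primitive}}w(v)e(\xi(v)+Xx(v)).
\end{align*}
Fix a non-zero weight $w_0\ge0$ of type $(1,0)$, and write $\cA,\cB$ for $\cA_{w_0},\cB_{w_0}$. Integrating over $\xi$ and then unfolding the sum over $v$, we find
\begin{equation}\label{start}
\int_\cY\cA\overline\cB=\zeta(2)^{-1}A(X,1)\int w_0^2\asymp XA(X,1).
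\end{equation}

\begin{lemma}\label{lines}
Let $\Lambda$ have the basis $u$, $u^*+zu$, with $\det(u^*,u)=1$, and let $\xi$ take the values $\beta,z'$ on it. Put
\[
I_{b,q}(t):=\int_\R w(v)\,e\Big(-\frac{tXu_1}{qv_1}+\Big(\beta-\frac bq\Big)\tau\Big)d\tau,\qquad v=qu^*+\tau u .
\]
Then, apart from the terms with $v\in\Z u$,
\[
\cA_w=\sum_{q\ne0}\sum_{b\in\Z}|q|^{-1}\cK(b,|q|;W_0I_{b,q})\,e\big(bz+q(z'-\beta z)\big).
\]
The same holds for $\cB_w$, with $S(X,b;|q|)I_{b,q}(1)$ in place of $\cK$. The term $(b,q)$ is negligible unless
\begin{equation}\label{range}
|q|\ll N\|u\|/s,\qquad|b-q\beta|\ll u_1^2+Z\|u\|^2/s .
\end{equation}
\end{lemma}
\begin{proof}
If $v=lc(u^*+zu)+ldu$, with $(c,d)=1$ and $q=lc$, then $x(v)=\bar d/c-l^2u_1/(qv_1)$. Poisson summation on each line $\det(v,u)=q$, in classes modulo $q$, gives the expansion. We have $q=v_1u_2-v_2u_1$, the amplitude varies on the scale $N/\|u\|$, and the phase has derivative
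\begin{equation}\label{phase}
q^{-1}(tXu_1^2/v_1^2+q\beta-b).
\end{equation}
So \eqref{range} follows by repeated integration by parts.
\end{proof}

The terms with $v\in\Z u$ vanish in all our applications. A sum over primitive $u\in\Lambda$ and $\beta\equiv\xi(u)$ unfolds the measure of $\cY$ to $\zeta(2)^{-1}du\,d\beta\,dz\,dz'$, with $z,z'\in[0,1]$. The terms of the expansion are orthogonal in $(z,z')$.

\subsection{Calculation of the mean squares - First Part}
Let $\mathcal C$ be the open cone of those $y$ with $|y_2|>|y_1|$ and
\[
cy_1^2+(y_2+c'y_1)y_3\ne0\qquad\text{for all }c\in[1/16,2],\ c'\in[-1,1].
\]
Every good plane spans a subspace meeting $\mathcal C$. Indeed, if $\nu_3=0$, take $|y_2|>|y_1|$ and $y_3$ large. If $\nu_2\nu_3\neq0$, take $(0,\nu_3,-\nu_2)$. If $\nu_2=0\neq\nu_3$, take $y_1=1$ and $y_2$ large. By compactness, there is a compact $\mathcal C_0\subset\mathcal C$ which contains a ball, and a disc of fixed radius in each such subspace. We put
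\[
\Delta(s,\mu):=1+s^{7/6}(U\mu)^{-1}+s^{-2/3}U^{-4}\mu^{-10}.
\]

\begin{proposition}\label{cone}
Let $w$ have type $(s,\vartheta)$, with $s\ge Z$, and let $R:=U\mu\succ s^{1/2}$. Let $M$ be the number of vectors of $\cL$ with $u$ primitive and $y\in R\,\mathcal C_0$. Then $\int_\cY M|\cA_w|^2\prec Xs^5\mu^9\Delta(s,\mu)$.
\end{proposition}
\begin{proof}
We unfold and use Lemma \ref{lines}. Since $q=v_1(y_2+c'y_1)/s$ with $|c'|\le1$, we have $|q|\asymp Q:=NR/s$. Put $\ell:=N/R$ and $\kappa:=|u_1|/R$. The integral $I_{b,q}$ has length $\ll\ell$, and for $j\ge2$ the $j$th derivative of its phase is $\asymp s\kappa^{j+1}\ell^{-j}$. By the definition of $\mathcal C$, the derivative \eqref{phase} is $\gg s/\ell$ unless $|b|\asymp R^2$. As $s\ge Z$, all other $b$ are negligible. Van der Corput's second derivative bound gives
\[
I_{b,q}^{(j)}(t)\ll\ell(1+s\kappa^3)^{-1/2}s^j .
\]
By \eqref{range}, given $b,q,u$, the variable $\beta$ is confined to an interval of length $\prec(1+s\kappa^2)/\ell$. Moreover $du=s^{-1}dy_1dy_2$, and the integral of $(1+s\kappa^2)/(1+s\kappa^3)$ over $\kappa\ll1$ is $\ll\log s$. As $\ell R^2/s=Q$, we obtain from Proposition \ref{hecke}
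\[
\int_\cY M|\cA_w|^2\prec Q^{-1}\sum_{|b|\asymp R^2}\sum_{q\asymp Q}\cK^*(b,q;s)^2\prec R^2X^{-4}Q^7s^{12}\Delta(s,\mu)=Xs^5\mu^9\Delta(s,\mu).\qedhere
\]
\end{proof}

\begin{corollary}\label{Abound}
\emph{(i)} Let $w$ be as above and $U\mu_2\succ s^{1/2}$. On the set where $\cL$ has a good plane of shape $(\mu_1,\mu_2)$, we have $\int|\cA_w|^2\prec Xs^5\mu_1\mu_2^8\Delta(s,\mu_2)$.

\emph{(ii)} On the set where $H\le H_0$, we have $\int|\cA|^2\prec XH_0^6$.
\end{corollary}
\begin{proof}
Suppose that $u,u'$ are the projections of part of a basis of $\cL$, and that $0<|\det(u,u')|\le X^{O(1)}$. No prime divides both $u$ and $u'$, as the kernel of $\cL\to\Lambda$ has rank one and this map is onto. If $0<|j|\le X^{O(1)}$ and $j$ is prime to $\det(u,u')$, then $iu+ju'$ is primitive provided $i$ avoids at most one class modulo each prime dividing $j\det(u,u')$. By inclusion--exclusion, this holds for a proportion $\succ1$ of any interval of length $\gg Z$.

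For (i), take $\mu=Z\mu_2$ and a reduced basis of the plane. The disc in $R\,\mathcal C_0$ contains all combinations with $i$ and $j$ in intervals of lengths $\gg Z\mu_2/\mu_1$ and $\gg Z$. So $M\succ\mu_2/\mu_1$.

For (ii), cut $w_0$ into $O(Z)$ weights with $s=Z$, and take $\mu=Z^2H_0$. In a reduced basis of $\cL$, with projections $u,u',u''$, the ball in $R\,\mathcal C_0$ contains a box of $\gg\mu^3$ points with all sides $\gg Z$. We apply the remark above to $u$ and $j'u'+j''u''$, with $(j',j'')=1$, omitting the at most two pairs for which the determinant vanishes. This gives $M\succ\mu^3$, while $\Delta\prec1$.
\end{proof}

\subsection{Calculation of the mean squares - Second Part}

\begin{proposition}\label{Bbound}
Let $\mu_1\prec1$, and let $\cY_\vartheta$ be the set where $\cL$ has a plane of shape $(\mu_1,\mu_2)$ in the coordinates of type $(s,\vartheta)$.

\emph{(i)} If $w$ has type $(s',\vartheta)$, with $s\prec s'\le s$, then $\int_{\cY_\vartheta}|\cB_w|^2\prec Xs^{-1}(\mu_1^3+\mu_1^2\mu_2^2U^{-2})$.

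\emph{(ii)} On a union of $O(s)$ sets $\cY_\vartheta$, we have $\int|\cB|^2\prec X(s\mu_1^3+\mu_1^2\mu_2^2U^{-2})$.
\end{proposition}
\begin{proof}
In (ii), put $s':=1$ and $w:=w_0$. In both cases $\|\cdot\|$ refers to $w$. Let $R:=U\mu_1$. The shortest vector of the plane is $(ru,N\beta)$, with $u$ primitive, $\xi(u)=(j+\beta)/r$, $(j,r)=1$, $r\|u\|\ll R$ and $\beta\ll D:=sR/N$. We unfold along $u$.

Suppose first that $R^2s/s'\ge Z^{-2}$. The integral $I_{b,q}(1)$ is the Fourier transform, at $\xi(u)-b/q$, of a function with squared $L^2$-norm $\ll N/\|u\|$. For given $r$ and real $\zeta$, the number of pairs $(j\bmod r,b)$ with $jq-br-\zeta\ll|q|D$ is $\ll(q,r)+|q|D$. By Weil's bound and Plancherel's formula, our integral is
\[
\prec\int_{\|u\|\ll R}\frac N{\|u\|}\sum_{0<q\ll N\|u\|/s'}\frac{(X,q)}q\sum_{r\ll R/\|u\|}\big((q,r)+qD\big)\,du\prec\frac{NR}{s'}+\frac{XR^2D}{s'^2}\prec\frac{Xs\mu_1^3}{s'^2}.
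\]
This is the first term in both bounds.

Now let $R^2s/s'<Z^{-2}$. Then \eqref{range} forces $|jq-br|<1$, so that $q=gr$ and $b=gj$. Selberg's identity and Weil's bound give $S(X,gj;|g|r)\prec r^{1/2}(X,g)$. We also have
\[
I_{b,q}(1)\ll\frac N{|u|}\Big(1+\frac{N|\beta|}{r|u|}\Big)^{-1/2}.
\]
To see this, assume that $N|\beta|/r|u|$ is large. If $|\beta|/r$ is at least twice the largest value of $Xu_1^2/|q|v_1^2$, we use the first derivative test. Otherwise $|q|$ is small compared with $N|u|$, so $|u_1|\asymp|u|$, and we use the second derivative test. Summing over $g$, we obtain, with $u':=ru$,
\[
|\cB_w|^2\prec\frac{Xr}{|u'|(|u'|+N|\beta|)} .
\]

For fixed $u$ and $\xi(u)$, consider the vectors of $\cL$ which lie in a given symmetric convex body and whose projection is not parallel to $u$. Their mean number over $(z,z')$ is a sum of areas of parallel sections of the body, the central one omitted. It is therefore at most $U^{-3}$ times the volume. On $\cY_\vartheta$, there are $\gg\mu_2/\mu_1$ such vectors with $|y|\ll U\mu_2$. So the relevant $(z,z')$ have measure $\ll\mu_1\mu_2^2$. Summing over $j$ and $r\le X^{O(1)}$, we get
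\[
\int_{\cY_\vartheta}|\cB_w|^2\prec\mu_1\mu_2^2\sum_r\frac1r\iint\frac{X\,du'\,d\beta}{|u'|(|u'|+N|\beta|)}\prec\mu_1\mu_2^2\frac{XR}{Ns},
\]
because $u'$ lies in a box of size $R\times R/s$. This gives the second term in both bounds.
\end{proof}

\subsection{Very short vectors}
Let $\cZ\subset\cY$ be the set where $\cL$ has a non-zero vector with $|u|+N|\beta|\le Z^{-4}$. A unimodular lattice has $O(X)$ primitive vectors of length $O(N)$. So Parseval's identity in $\xi$ gives
\begin{equation}\label{cusp}
\int_{\min\Lambda\le\delta}|\cB|^2\ll X\delta^2 .
\end{equation}

\begin{proposition}\label{short}
We have $\int_\cZ|\cA\cB|\prec X$.
\end{proposition}
\begin{proof}
Write the short vector as $(ru,N\beta)$, as in the last proof, and restrict to $|u|\asymp\delta$. By \eqref{range}, only the terms with $b/q=j/r$ remain. Put $\lambda_q:=N\delta/|q|\gg1$. The function $I_{b,q}(t)$ is a superposition, of total mass $\ll N/\delta$, of functions $e(xt)$ with $1+|x|\asymp\lambda_q$. By \eqref{phase}, it is negligible unless $\lambda_q\le Z(1+N|\beta|/r\delta)$. In that case $|q|r\lambda_q^2=Nr\delta\lambda_q\ll NZ^{-3}$, and Proposition \ref{major} applies.

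By \eqref{range}, each class $b\bmod q$ confines $\xi(u)$ to a set of measure $\prec\lambda_q\delta/N$. Hence
\[
\int|\cA|^2\prec\delta^2\sum_{0<q\ll N\delta}q\cdot\frac{\lambda_q\delta}N\cdot\Big(\frac N{\delta q}Xq^{-3/2}\lambda_q^{-k}\Big)^2\ll X\delta^{-2}.
\]
We combine this with \eqref{cusp} and sum over dyadic $\delta\gg1/N$.
\end{proof}

\section{The Petersson Norm}

\begin{theorem}\label{main}
Let $F$ be a Siegel cusp form of weight $k$ for $\Sp_6(\Z)$. For every $\eps>0$, its Fourier--Jacobi coefficients satisfy
\[
\langle\phi_m,\phi_m\rangle\ll_{F,\eps}m^{k-1+\eps}.
\]
\end{theorem}

If $F\ne0$, the exponent $k-1$ cannot be lowered, in view of the pole at $s=k$ recalled in the Introduction. By \eqref{lower} and \eqref{start}, we have to show that $\int_\cY\cA\overline\cB\prec X$. We will use Corollary \ref{Abound}(ii) where $\cL$ is balanced or has a sufficiently rare short vector, and Corollary \ref{Abound}(i) elsewhere. The second choice requires cutting $w_0$ into weights for which a given plane is good.

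Choose a smooth $w_*$ supported in $[-1,1]$ with $\sum_jw_*(x-j)=1$. We build a tree with root $w_0$. The children of a weight $w$ of type $(s,\vartheta)$ are the non-zero products $w(v)w_*(Zsv_2/v_1-j)$, of type $(Zs,j/Zs)$. Only $O(1/\eps)$ generations will occur, so there are $O(s)$ nodes with a given $s$.

The planes of $\cL$ correspond to the decompositions $\xi(u)=\xi_0(u)+\eta\cdot u/N$, with $\xi_0$ of finite order $n$ and $\eta\in\R^2$. The plane is $\{(u,\eta\cdot u)\mid u\in\ker\xi_0\}$, and it is orthogonal to the primitive dual vector $nN^{-1}(-\eta,1)$. For a triple $(\Lambda,\xi_0,\eta)$, we write $1/(UH)$ for the length of this vector. We subdivide the root, and go on subdividing a node as long as
\begin{equation}\label{bad}
|\eta_1+\vartheta\eta_2|+s<2|\eta_2|/s .
\end{equation}
The resulting leaves add up to $w_0$.

In the coordinates of a node, the dual vector is $nN^{-1}(-\eta_1-\vartheta\eta_2,-\eta_2/s,s)$. Applying \eqref{bad} to the parent when $s>Z$, we find for the shape of the plane, at each leaf and at the root,
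\begin{equation}\label{shape}
(Hs)^{-1}\ll\mu_1\mu_2\prec(Hs)^{-1},\qquad Hs^2\prec U^2 .
\end{equation}
Replacing $\eta$ by $t\eta$, with $1\le t\le2$, changes $H,\mu_1,\mu_2$ by bounded factors. The plane of $(\Lambda,\xi_0,t\eta)$ is good at every leaf of $(\Lambda,\xi_0,\eta)$.

\begin{defn}
Let $U\mu_1$ be the exact minimum of the plane at a node. The triple is \emph{selected} if $U\mu_1\ge Z^{-5}$ at the root, and $s\mu_1^3\ge ZH^{-6}$ at the root and at every leaf. Fix a smooth $g\ge0$ supported in $[1,2]$, of integral one. We put
\[
\chi(\Lambda,\xi):=\sum_{\xi_0+\eta/N=\xi}\int\mathbf 1\{(\Lambda,\xi_0,\eta/t)\text{ is selected}\}\,g(t)\,dt .
\]
\end{defn}

At most one term of this sum is non-zero, and so $0\le\chi\le1$. Indeed, let $\nu$ be the dual vector of a non-zero term and $\nu'$ an independent dual vector. Then $U^3\,\nu\times\nu'$ is a non-zero vector of the plane, so it has length $\gg Z^{1/3}UH^{-2}$. Hence $|\nu'|\gg Z^{1/3}|\nu|$, and $\pm\nu$ are the only shortest dual vectors.

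\begin{proposition}\label{unselected}
We have $\int_\cY(1-\chi)|\cA\cB|\prec X$.
\end{proposition}
\begin{proof}
By Proposition \ref{short}, we may remove $\cZ$. We fix $H$ dyadically. By Corollary \ref{Abound}(ii), it is enough to show that $\int|\cB|^2\prec XH^{-6}$ on the set where $\chi<1$.

Suppose first that a shortest dual vector has last coordinate zero. Then $\Lambda$ has a primitive vector $u$ of length $1/(UH)$. If $H^2\le Z^6U$, then \eqref{cusp} suffices. Otherwise $N|u|^2\le Z^{-6}$. Any term allowed by \eqref{range} would then give a vector $(qu,N(q\beta-b))\in\cL$ of length $\ll Z^{-5}$, so $\cB$ is negligible outside $\cZ$.

In the remaining case, a shortest dual vector comes from a triple, and some dilate of this triple is not selected. Outside $\cZ$, the first condition for selection holds. So at the root or at some leaf we have $s\mu_1^3\prec H^{-6}$, together with \eqref{shape} and $\mu_1\succ1/(sU)$. These give $H^6\prec s^2U^3$, and therefore
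\[
\mu_1^2\mu_2^2U^{-2}\prec(HsU)^{-2}\prec H^{-6}.
\]
Proposition \ref{Bbound}(ii), summed over $s$ and dyadic $\mu_1,\mu_2$, completes the proof.
\end{proof}

\begin{proposition}\label{selected}
We have $\int_\cY\chi\cA\overline\cB\prec X$.
\end{proposition}
\begin{proof}
After a change of variable, the integral is
\[
\int\sum_{\xi_0}\int_{\text{selected}}\ \sum_{w\text{ leaf}}\int(\cA_w\overline\cB)(\Lambda,\xi_0+t\eta/N)\,t^2g(t)\,dt\,\frac{d\eta}{N^2}\,d\Lambda .
\]
We first localise $\cB$. Open the two sums, over $v$ and $v'$ say. The integral over $t$ is negligible unless $|\eta\cdot(v-v')|\le ZN$. If $s>Z^2$, then \eqref{bad} for the parent gives $|\eta_1+\vartheta\eta_2|\ll Z|\eta_2|/s$ and $|\eta_2|\gg(s/Z)^2$, whence $v_2'/v_1'-\vartheta\ll Z/s$. So we may replace $\cB$ by $\cB_{w'}$, where $w'$ has type $(s/Z^2,\vartheta)$ and depends only on $w$. If $s\le Z^2$, we keep $w'=w_0$, for which Proposition \ref{Bbound}(ii) gives the same bound as (i).

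We now take absolute values, and fix $t$, $s$ and dyadic $H,\mu_1,\mu_2$. Each point of $\cY$ occurs at most once. By \eqref{shape}, we have $U\mu_2\succ s^{1/2}$. We apply Cauchy's inequality, Corollary \ref{Abound}(i) and Proposition \ref{Bbound} at each of the $O(s)$ nodes. The square of the total is
\[
\prec X^2s^6\mu_1\mu_2^8\,(\mu_1^3+\mu_1^2\mu_2^2U^{-2})\,\Delta(s,\mu_2).
\]
By \eqref{shape} and the conditions for selection,
\[
\mu_1^2\ll\mu_1\mu_2\prec(Hs)^{-1},\qquad H^{-6}\prec s\mu_1^3,\qquad(\mu_1U)^{-1}\prec s,\qquad Hs^2\prec U^2 .
\]
The first two of these imply $s\prec H^9$. The six terms multiplying $X^2$ are then
\begin{align*}
s^6\mu_1^4\mu_2^8&\prec s^{-2}H^{-8}\mu_1^{-4}\prec s^{-2/3},\\
s^{43/6}\mu_1^4\mu_2^7U^{-1}&\prec s^{1/6}H^{-7}\mu_1^{-3}U^{-1}\prec s^{7/6}(HU)^{-1}\prec s^{1/6}H^{-3/2},\\
s^{16/3}\mu_1^4\mu_2^{-2}U^{-4}&\prec s^{13/3}H^{-1}U^{-4}\prec s^{1/3}H^{-3},\\
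s^6\mu_1^3\mu_2^{10}U^{-2}&\prec s^{-4}H^{-10}\mu_1^{-7}U^{-2}\prec s^{-7/3}(\mu_1U)^{-2}\prec s^{-1/3},\\
s^{43/6}\mu_1^3\mu_2^9U^{-3}&\prec s^{-11/6}H^{-9}\mu_1^{-6}U^{-3}\prec s^{-1/3}\mu_1^{-3/2}U^{-3}\prec s^{7/6}U^{-3/2},\\
s^{16/3}\mu_1^3U^{-6}&\prec s^{-2/3}.
\end{align*}
Each of them is $\prec1$.
\end{proof}

Propositions \ref{unselected} and \ref{selected}, with \eqref{start}, give $A(X,1)\ll X^{C\eps}$ for an absolute constant $C$. As $\eps$ is arbitrary, \eqref{lower} proves Theorem \ref{main}.

\end{document}
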